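# The sharp Hörmander–Mikhlin theorem for group cocycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $b:G\to\mathbb R^n$ be a cocycle of a discrete group. Junge, Mei and Parcet proved that $m\circ b$ is an $L_p$ Fourier multiplier on the von Neumann algebra of $G$ if $m$ satisfies Mikhlin's condition with an extra power decay at $0$ and $\infty$. We replace the power by the optimal power of a logarithm. We also prove the weak type $(1,1)$ estimate for arbitrary discrete groups, and we find the critical smoothness for every $p$. Without decay, the critical Hölder exponent is $\max(n,2n-3)\,|1/p-1/2|$. In particular, the classical Mikhlin condition suffices for all groups and all $1<p<\infty$ if and only if $n\le4$. Our examples disprove a published version of the theorem without decay. We prove that version, with a weak type endpoint, for groups without nonabelian free subgroups.

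## 1. Introduction

Let $G$ be a discrete group, and let $\mathcal LG$ be the von Neumann algebra generated by its left regular representation $(\lambda_g)$, with trace $\tau(\lambda_g)=\delta_{g,e}$. An *$n$-dimensional cocycle* consists of a homomorphism $\alpha:G\to O(n)$ and a map $b:G\to\mathbb R^n$ with $b(gh)=b(g)+\alpha_gb(h)$. For $m:\mathbb R^n\to\mathbb C$, always assumed continuous off the origin, put
$$T_m\lambda_g=m(b(g))\lambda_g .$$

### Previous results

The main theorem of Junge, Mei and Parcet [JMP14, Theorem A] says that $T_m$ is completely bounded on $L_p(\mathcal LG)$ for $1<p<\infty$ if, for some $\varepsilon>0$,
$$|\partial^\beta m(\xi)|\lesssim|\xi|^{-|\beta|}\min\{|\xi|^{\varepsilon},|\xi|^{-\varepsilon}\},\qquad|\beta|\le[n/2]+1.\tag{1}$$
They remove $\varepsilon$ if $G$ is abelian, if $\alpha(G)$ is finite, if $m$ is radial, or if there is a second smooth lifting through the right cocycle. Their Theorem B removes it under a Schur multiplier condition, using $n+2$ derivatives.

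The strongest later statement is [JMP18, Theorem B1]. It asserts $L_p$-boundedness for all groups and cocycles under Hörmander's Sobolev condition of any order $s>n/2$, with no decay. **Theorem 3 below shows that this statement is false for every $n\ge3$.** Our examples do not affect the Riesz transform estimates, Theorems A1 and A2, of that paper.

For Schur multipliers, Conde-Alonso, González-Pérez, Parcet and Tablate proved a Hörmander–Mikhlin theorem assuming smoothness in both variables [CGPT23], and extended it to groups [CGPT22]. The following is known at $p=1$.

- Cadilhac, Conde-Alonso and Parcet [CCP22] proved that $T_m$ is of weak type $(1,1)$ for radial $m$ and amenable $G$.
- Tian [Ti26] proved the weak type $(1,1)$ form of the Schur multiplier theorem.
- Hong, Wang, Wang and Xu [HWWX26] treated scalar convolution kernels under Hörmander's integral condition, and transferred the result along trace-preserving actions of $\mathbb R^n$.

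These results do not cover general cocycles. When $\alpha$ is nontrivial, the maps $\lambda_g\mapsto e^{i\langle b(g),x\rangle}\lambda_g$ are generally not automorphisms. Moreover, Fourier–Schur transference fails for free groups [GPPW26].

### New results

Fix a smooth radial $\varphi$ supported in $\{1/2\le|\xi|\le2\}$ with $\sum_{j\in\mathbb Z}\varphi(2^{-j}\xi)=1$ for $\xi\neq0$. Let $X$ be the $L_2$-Sobolev space $H^s(\mathbb R^n)$ or the Hölder space $C^s(\mathbb R^n)$. For integer $s$, the latter means bounded continuous derivatives up to order $s$. For $\gamma\ge0$ put
$$\|m\|_{X,\gamma}=|m(0)|+\sup_{j\in\mathbb Z}\,(1+|j|)^\gamma\,\|\varphi\,m(2^j\cdot)\|_X .$$
The case $\gamma=0$ is the classical condition. Condition (1) gives exponential decay in $|j|$.

Write $d(x;\mu)$ for the trace of $1_{(\mu,\infty)}(|x|)$. Let $\|T\|_{\rm weak}$ be the least $C$ such that
$$\mu\,d\big((\mathrm{id}\otimes T)f;\mu\big)\le C\|f\|_1$$
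for all $\mu>0$ and all finite sums $f=\sum f_g\otimes\lambda_g$ with matrix coefficients of any size. Let $\|T\|_{p,\rm cb}$ be the corresponding matrix-amplified norm on $L_p$.

**Theorem 1 (endpoint).** *Let $G$ be any discrete group with an $n$-dimensional cocycle. Assume one of the following:*

1. *$X=H^s$ and $s>\frac n2+(n-2)_+(\frac12-\gamma)_+$.*
2. *$X=C^s$ and $s>\frac n2+(n-3)_+(\frac12-\gamma)_+$.*
3. *$X=H^s$, $s>\frac n2$, $\gamma=0$, and $\alpha(G)$ is virtually abelian. The last condition holds whenever $G$ has no nonabelian free subgroup, in particular for amenable $G$.*

*Then*
$$\|T_m\|_{\rm weak}\le C\|m\|_{X,\gamma},\qquad\|T_m\|_{p,\rm cb}\le C\frac{p^2}{p-1}\|m\|_{X,\gamma}\quad(1<p<\infty).$$
*The constant depends only on $n,s,\gamma$ and, in case 3, on the number of components of $\overline{\alpha(G)}$.*

For $1<p<\infty$ set
$$\delta=\Big|\frac1p-\frac12\Big|,\qquad s(n,p,\gamma)=n\delta+(n-3)_+(\delta-\gamma)_+ .$$

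**Theorem 2 (fixed $p$).** *If $s>s(n,p,\gamma)$, then $\|T_m\|_{p,\rm cb}\le C_{n,p,s,\gamma}\|m\|_{C^s,\gamma}$ for every discrete group and every $n$-dimensional cocycle.*

**Theorem 3 (sharpness).** *For each $n$ there is a countable group $G_n$, with a cocycle whose range spans $\mathbb R^n$, such that the following holds.*

1. *Let $s>0$. If $T_m$ is bounded on $L_p(\mathcal LG_n)$ whenever $\|m\|_{C^s,\gamma}<\infty$, then $s\ge s(n,p,\gamma)$.*
2. *Let $n\ge3$ and $s>n/2$. If $T_m$ is bounded on $L_p(\mathcal LG_n)$ whenever $\|m\|_{H^s,\gamma}<\infty$, then $s\ge\frac12+(2n-3)\delta-(n-2)\gamma$.*

Letting $p\to\infty$ shows that the indices in Theorem 1 cannot be lowered. For $\gamma=0$ and $n/2<s<n-1$, part 2 gives a symbol that satisfies Hörmander's condition of order $s$ but is unbounded on $L_p$ for large $p$. This is the counterexample to [JMP18, Theorem B1].

The optimal form of [JMP14, Theorem A] follows.

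**Corollary 4.** *Put $\gamma_n=0$ for $n\le4$, $\gamma_n=\frac{n-4}{2n-6}$ for odd $n\ge5$, and $\gamma_n=\frac{n-5}{2n-6}$ for even $n\ge6$. For $m\in C^{[n/2]+1}(\mathbb R^n\setminus\{0\})$ and $\gamma\ge0$, the condition*
$$|\partial^\beta m(\xi)|\lesssim|\xi|^{-|\beta|}\big(1+\big|\log|\xi|\big|\big)^{-\gamma},\qquad|\beta|\le[n/2]+1,\tag{2}$$
*implies complete boundedness of $T_m$ on $L_p(\mathcal LG)$ for all groups, all $n$-dimensional cocycles and all $1<p<\infty$ if and only if $\gamma\ge\gamma_n$. It implies weak type $(1,1)$ if $\gamma>\gamma_n$ or $n\le4$.*

Thus $\gamma=1/2$ works in every dimension, and no smaller exponent does. For $n=5$, the classical Mikhlin condition fails to give $L_p$-boundedness when $p>14$. We do not decide the cases of equality in Theorems 1 and 2.

### Method and credit

Adjoining the compact group $\overline{\alpha(G)}$ to $\mathcal LG$ turns $T_m$ into a convolution on $\mathbb R^n$ with a noncommuting kernel. This step needs no amenability. For $L_p$ bounds we use the BMO strategy and the Schur condition of [JMP14, Theorem B].

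For the weak type bound we use the Calderón–Zygmund decomposition of [Pa09, CCP22], which is built on Cuculescu's projections [Cu71]. The kernel moves these projections. However, a symbol of angular degree $N$ enlarges their traces only by a power of $N$, and raising the height of the decomposition reduces this loss to $N^\varepsilon$.

The counterexamples use Schur orthogonality on $O(n)$. For general Schur symbols, the insufficiency of one-sided smoothness was observed in [CLM22]. Section 6 is independent of Sections 3–5.

## 2. Preliminaries

We use standard facts on noncommutative $L_p$ spaces [FK86, PX03], including Hölder's inequality and the Riesz–Thorin and Marcinkiewicz theorems. In particular,
$$d(x+y;\mu+\mu')\le d(x;\mu)+d(y;\mu')\qquad(\mu,\mu'\ge0).\tag{3}$$
The *rank* $\operatorname{rk}x=d(x;0)$ is therefore subadditive. It also satisfies $\operatorname{rk}(uxv)\le\operatorname{rk}x$.

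We need Musat's interpolation theorem [Mu03]. Let $(E_k)_{k\ge0}$ be the conditional expectations of a generating filtration of a finite von Neumann algebra, and put $E_{-1}=0$. Define $\|h\|_{\rm BMO}$ as the larger of $\sup_k\|E_k|h-E_{k-1}h|^2\|^{1/2}$ and the same expression for $h^*$. Then $[\mathrm{BMO},L_2]_{2/p}=L_p$ for $2<p<\infty$, with constants depending only on $p$.

The sphere $\mathbb S=\mathbb S^{n-1}$ and all compact groups carry their invariant probability measures. Let $\mathcal H_l$ be the space of spherical harmonics of degree $l$, and let $d_l=\dim\mathcal H_l$. For $n\ge3$, these spaces are inequivalent irreducible representations of $O(n)$, the sequence $d_l$ increases, and $d_l\asymp(1+l)^{n-2}$ [SW71].

Put $A=\{1/4\le|\xi|\le4\}$. A *regular symbol* is a finite sum
$$m(\xi)=\sum_jm_j(2^{-j}\xi),$$
where each $m_j$ is smooth and supported in $A$. The decomposition is part of the data. At most five terms are nonzero at any point. We attach three quantities to $m$.

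- For $t>n/2$, let $B_t(m)=\sup_j\|m_j\|_{H^t}$.
- For a compact subgroup $K\subset O(n)$, let $\|m\|_K$ be the infimum of $\sup_\theta\|a(\theta)\|_{\ell_2}\,\sup_\xi\|c(\xi)\|_{\ell_2}$ over all factorizations
$$m(\theta\xi)=\sum_ia_i(\theta)c_i(\xi)\qquad(\theta\in K,\ \xi\in\mathbb R^n)$$
with continuous $a_i$. This is a norm, and it dominates $\|m\|_\infty$.
- Let $R(m)$ be the dimension of the span in $C(O(n))$ of the functions $\theta\mapsto m(\theta\xi)$, $\xi\in\mathbb R^n$.

## 3. Convolution with rotated kernels

**Proposition 5.** *Let $K\subset O(n)$ be a compact group containing $\alpha(G)$. Let $m$ be regular, let $t>n/2$, and put $M=B_t(m)+\|m\|_K$.*

*(a) For $1<p<\infty$, we have $\|T_m\|_{p,\rm cb}\le C_{n,t,p}\,M$.*

*(b) If $R(m)<\infty$, then $\|T_m\|_{\rm weak}\le C_{n,t,\varepsilon}\,R(m)^\varepsilon M$ for every $\varepsilon>0$.*

The proof occupies this section. Normalize $M=1$. Since we test on finite sums, we may assume that $G$ is countable.

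### Step 1: transference

Let $\mathcal N$ be a matrix algebra tensored with $L_\infty(K)\rtimes G$, where $\lambda_ga\lambda_g^*=a(\alpha_g^{-1}\cdot)$. Give it its canonical finite trace $\tau$. For $x\in\mathbb R^n$ define
$$\pi_x(\lambda_g)=e_{x,g}\lambda_g,\qquad e_{x,g}(\theta)=e^{i\langle b(g),\theta x\rangle}.$$
The cocycle law gives $e_{x,g}(\theta)e_{x,h}(\alpha_g^{-1}\theta)=e_{x,gh}(\theta)$. So $\pi_x$ is a trace-preserving $*$-homomorphism, also with matrix coefficients. It therefore preserves distribution functions.

Let $\check m$ be the inverse Fourier transform of $m$. It is a Schwartz function. Define $\mathbf k(y),\mathbf m(\xi)\in C(K)\subset\mathcal N$ by
$$\mathbf k(y)(\theta)=\check m(\theta y),\qquad\mathbf m(\xi)(\theta)=m(\theta\xi).$$
Let $\mathcal A=L_\infty(\mathbb R^n)\bar\otimes\mathcal N$, with trace $\operatorname{Tr}=\int\otimes\,\tau$, and put
$$\mathcal TF(x)=\int\mathbf k(y)F(x-y)\,dy,\qquad\text{so that}\qquad\widehat{\mathcal TF}(\xi)=\mathbf m(\xi)\widehat F(\xi).$$
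If $f$ is a finite sum and $F(x)=\pi_x(f)$, the substitution $y\mapsto\theta y$ gives $\mathcal TF(x)=\pi_x(T_mf)$. Hence, for $|x|\le L-\sqrt L$,
$$\big\|\mathcal T(1_{B(0,L)}F)(x)-\pi_x(T_mf)\big\|_\infty\le\|f\|_\infty\int_{|y|\ge\sqrt L}\|\mathbf k(y)\|_\infty\,dy=:\epsilon_L\longrightarrow0.$$
If $\mathcal T$ has weak type $(1,1)$ with constant $C$, it follows that
$$|B(0,L-\sqrt L)|\;d(T_mf;\mu+\epsilon_L)\le C\mu^{-1}|B(0,L)|\,\|f\|_1.$$
Letting $L\to\infty$ gives the same weak type bound for $T_m$. The same argument transfers $L_p$ bounds. It therefore suffices to prove (a) and (b) for $\mathcal T$.

### Step 2: kernel estimates

Fix $0<\eta<\min(1,t-n/2)$. We claim that, for $r\ge2|z|>0$,
$$r^{n/2}\|\check m(\cdot-z)-\check m\|_{L_2(|y|\ge r)}\lesssim(|z|/r)^\eta.\tag{4}$$
Indeed, $\check m=\sum_j2^{jn}\check m_j(2^j\cdot)$. Since $m_j$ is supported in $A$, both $(1+|y|)^t\check m_j$ and $(1+|y|)^t\nabla\check m_j$ have $L_2$ norm $\lesssim1$. With $u=2^jr$, the $j$-th term thus contributes to (4) at most a constant times
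$$\min(1,u|z|/r)\,u^{n/2}(1+u)^{-t}\le(|z|/r)^\eta\,u^{n/2+\eta}(1+u)^{-t}.$$
Summing over $j$ proves (4).

Put $D_z(y)=\mathbf k(y-z)-\mathbf k(y)$ and $A_\nu=\{2^\nu r\le|y|<2^{\nu+1}r\}$. Since (4) is uniform over rotations of $z$,
$$\sum_{\nu\ge0}|A_\nu|^{1/2}\Big\|\int_{A_\nu}|D_z(y)|^2dy\Big\|_\infty^{1/2}\lesssim(|z|/r)^\eta.$$
For $H\in\mathcal A$ and $v\in L_1(\mathcal N)$, this implies
$$\Big\|\int_{|y|\ge r}D_z(y)H(y)\,dy\Big\|_\infty\lesssim(|z|/r)^\eta\|H\|_\infty,\tag{5}$$
$$\int_{|y|\ge r}\|D_z(y)v\|_1\,dy\lesssim(|z|/r)^\eta\|v\|_1.\tag{6}$$
For (5), use $\|\int DH\|\le\|\int DD^*\|^{1/2}\|\int H^*H\|^{1/2}$ on each $A_\nu$, noting that $D_z(y)$ is normal. For (6), write $v=v_1v_2$ with $\|v_1\|_2=\|v_2\|_2=\|v\|_1^{1/2}$, and use
$$\int_{A_\nu}\|D_zv\|_1\le|A_\nu|^{1/2}\,\tau\Big(v_1^*\int_{A_\nu}|D_z|^2\;v_1\Big)^{1/2}\|v_2\|_2 .$$

For a cube $Q$ with centre $c_Q$ and half-diameter $\rho_Q$, write $Q^*=B(c_Q,3\rho_Q)$.

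### Step 3: proof of (a)

Let $F$ be bounded and compactly supported. Plancherel's theorem gives
$$\int(\mathcal TF)^*\mathcal TF\le\int F^*F.\tag{7}$$
In particular, $\mathcal T$ is a contraction on $L_2(\mathcal A)$.

Choose a factorization $\mathbf m(\xi)=\sum c_i(\xi)a_i$ with $\sum|c_i(\xi)|^2\le1$ and $\sum a_ia_i^*\le2$. The operator Cauchy–Schwarz inequality gives $\mathbf m(\xi)ZZ^*\mathbf m(\xi)^*\le\sum a_iZZ^*a_i^*$. Take $Z=\widehat F(\xi)$ and use Plancherel again:
$$\Big\|\int\mathcal TF(\mathcal TF)^*\Big\|\le\Big\|\sum_ia_i\Big(\int FF^*\Big)a_i^*\Big\|\le2\Big\|\int FF^*\Big\|.\tag{8}$$

Given a cube $Q$, write $F=F'+F''$ with $F'=1_{Q^*}F$. By (5), $\|\mathcal TF''(x)-\mathcal TF''(c_Q)\|\lesssim\|F\|_\infty$ on $Q$. Apply (7) and (8) to $F'$. Writing $h_Q$ for the mean of $h$ on $Q$, we obtain
$$\Big\|\frac1{|Q|}\int_Q|h-h_Q|^2\Big\|\lesssim\|F\|_\infty^2\qquad\text{for }h=\mathcal TF\text{ and }h=(\mathcal TF)^*.\tag{9}$$

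Fix a cube $Q_0$, and give $L_\infty(Q_0)\bar\otimes\mathcal N$ its dyadic filtration. Then $1_{Q_0}\mathcal T1_{Q_0}$ maps $L_\infty$ to BMO, uniformly in $Q_0$. Indeed, the term $k=0$ of the BMO norm is controlled by (7) and (8). The other terms are controlled by (9), because $E_kh\le2^nE_{k-1}h$ for $h\ge0$.

Apply Musat's theorem and let $Q_0\uparrow\mathbb R^n$. This proves (a) for $p\ge2$. The adjoint of $\mathcal T$ is the operator associated with $\overline m$, so duality gives $1<p<2$.

### Step 4: proof of (b)

Put $R=R(m)\ge1$. The operator $\mathcal T$ is bounded on $L_1(\mathcal A)$, since its kernel is integrable. By density and decomposition into positive parts, we may assume that $F\ge0$ is a compactly supported dyadic step function with values in $\mathcal N$. Fix $\mu>0$ and set
$$\Lambda=R\mu .$$

*The decomposition.* Now let $E_k$ average over dyadic cubes of side $2^{-k}$, and put $F_k=E_kF$. Choose $k_0<k_1$ with $F_{k_0}\le\Lambda$ and $F_{k_1}=F$. Cuculescu's projections are defined by $q_{k_0}=1$ and
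$$p_k=1_{(\Lambda,\infty)}(q_{k-1}F_kq_{k-1}),\qquad q_k=q_{k-1}-p_k\qquad(k_0<k\le k_1).$$
They are constant on cubes of generation $k$. By construction, and since $F_k\le2^nF_{k-1}$,
$$q_kF_kq_k\le\Lambda,\qquad p_kF_kq_k=0,\qquad\Lambda p_k\le p_kF_kp_k\le2^n\Lambda p_k .$$
With $w_k=\operatorname{Tr}(p_kF)$, we get $\Lambda\operatorname{Tr}p_k\le w_k$ and $\sum w_k\le\|F\|_1$.

Telescoping $q_{k-1}Fq_{k-1}-q_kFq_k$ gives $F=U+\sum_kV_k$, where
$$U=q_{k_1}Fq_{k_1}+\sum_kp_kF_kp_k,\qquad V_k=p_k(F-F_k)p_k+p_kFq_k+q_kFp_k .$$
We split
$$\mathcal TF=\mathcal TU+Z_{\rm near}+Z_{\rm far},\qquad Z_{\rm near}=\sum_k\sum_Q1_{Q^*}\mathcal T(1_QV_k),$$
where $Q$ runs over cubes of generation $k$. Only finitely many terms are nonzero.

*The good part.* We have $0\le U\le2^n\Lambda$ and $\|U\|_1=\|F\|_1$. By (a) with $p=1+\varepsilon$,
$$d(\mathcal TU;\mu)\lesssim\mu^{-1-\varepsilon}\Lambda^\varepsilon\|F\|_1=R^\varepsilon\mu^{-1}\|F\|_1.\tag{10}$$

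*The near part.* Let $p_Q$ be the value of $p_k$ on $Q$. Then $1_QV_k=p_Qu+vp_Q$ for some bounded compactly supported functions $u,v$. By the definition of $R$ and Fourier inversion, $\mathbf k(y)=\sum_{i=1}^R\phi_i(y)a_i$ with $a_i\in C(K)$ and scalar Schwartz functions $\phi_i$. Thus
$$1_{Q^*}\mathcal T(1_QV_k)=\sum_{i=1}^Ra_i(1_{Q^*}\otimes p_Q)(\phi_i*u)+(\mathcal Tv)(1_{Q^*}\otimes p_Q).$$
This has rank at most $(R+1)|Q^*|\tau(p_Q)$. Therefore
$$\operatorname{rk}Z_{\rm near}\lesssim R\sum_k\operatorname{Tr}p_k\le R\Lambda^{-1}\|F\|_1=\mu^{-1}\|F\|_1.\tag{11}$$

*The far part.* We have $p_kFq_k=\sum_{k<i\le k_1}\beta_{k,i}$, where
$$\beta_{k,i}=p_k(F-F_{i-1})q_{i-1}-p_k(F-F_i)q_i=p_kFp_i+p_kF_iq_i-p_kF_{i-1}q_{i-1}.$$
The first expression shows that $E_{i-1}\beta_{k,i}=0$. Hölder's inequality gives $\|p_kFp_i\|_1\le(w_kw_i)^{1/2}$. For $i\ge k$ it also gives
$$\|p_kF_iq_i\|_1\le\|p_k\|_2\,\|p_kF_i^{1/2}\|_2\,\|F_i^{1/2}q_i\|_\infty\le(\operatorname{Tr}p_k)^{1/2}w_k^{1/2}\Lambda^{1/2}\le w_k .$$
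Hence $\|\beta_{k,i}\|_1\le(w_kw_i)^{1/2}+2w_k$.

For $l\ge0$, let $V_{k,l}=\beta_{k,k+l+1}+\beta_{k,k+l+1}^*$, adding $p_k(F-F_k)p_k$ when $l=0$. Terms with $i>k_1$ are understood to be zero. Then
$$V_k=\sum_{l\ge0}V_{k,l},\qquad E_{k+l}V_{k,l}=0,\qquad\sum_k\|V_{k,l}\|_1\le8\|F\|_1 .$$

Let $Q$ have generation $k$, and let $Q'\subset Q$ have generation $k+l$ and centre $c'$. By the cancellation,
$$\mathcal T(1_{Q'}V_{k,l})(x)=\int_{Q'}D_{y-c'}(x-c')V_{k,l}(y)\,dy.$$
Here $|y-c'|\le2^{-l}\rho_Q$, while $|x-c'|\ge2\rho_Q$ for $x\notin Q^*$. By (6), the $L_1$ norm of this function outside $Q^*$ is $\lesssim2^{-\eta l}\|1_{Q'}V_{k,l}\|_1$. Summing over $Q',Q,k,l$ gives
$$\|Z_{\rm far}\|_1\lesssim\|F\|_1.\tag{12}$$

By (3) and (10)–(12), $d(\mathcal TF;2\mu)\lesssim R^\varepsilon\mu^{-1}\|F\|_1$. This proves Proposition 5. ∎

## 4. Schur norms and angular decomposition

We say that a regular symbol has *angular degree at most $N$* if $m_j(r\,\cdot)|_{\mathbb S}\in\bigoplus_{l\le N}\mathcal H_l$ for all $j$ and all $r>0$. We always take $N\ge1$.

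Let $\mathcal E_N\subset C(O(n))$ be spanned by the functions $\theta\mapsto Y(\theta\omega)$ with $\omega\in\mathbb S$, $Y\in\mathcal H_l$ and $l\le N$. These are matrix coefficients of the representations $\mathcal H_l$. Hence, for angular degree at most $N$,
$$R(m)\le\dim\mathcal E_N\le\sum_{l\le N}d_l^2\lesssim N^{(2n-3)_+}.\tag{13}$$

**Lemma 6.** *Let $m$ be regular and let $t>n/2$.*

*(a) We have $\|m\|_{O(n)}\lesssim\big(\sum_j\|m_j\|_{H^t}^2\big)^{1/2}$.*

*(b) If $n\ge3$ and $m$ has angular degree at most $N$, then*
$$\|m\|_{O(n)}\lesssim N^{n-3/2}\sup_{r>0}\|m(r\,\cdot)\|_{L_2(\mathbb S)}.$$

*(c) Suppose that $K$ has $\iota$ components and that its identity component is a torus. If $m$ has angular degree at most $N$, then*
$$\|m\|_K\lesssim\iota^{1/2}\big(\log(2+N)\big)^{n/4}B_t(m).$$

*Proof.* (a) Point evaluations are uniformly bounded on $H^t$. The vector $a(\theta)=(m_j\circ\theta)_j\in\ell_2(H^t)$ depends continuously on $\theta$ and has norm $(\sum\|m_j\|_{H^t}^2)^{1/2}$. We obtain $m(\theta\xi)$ by applying to it the functional
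$$(u_j)\mapsto\sum_{j:\,2^{-j}\xi\in A}u_j(2^{-j}\xi).$$
This sum has at most five terms, so the functional has norm $\lesssim1$.

(b) Let $(a_i)$ be an orthonormal basis of $\mathcal E_N\subset L_2(O(n))$. This space is translation invariant, so $\sum|a_i(\theta)|^2=\dim\mathcal E_N$ for all $\theta$. Expanding $m(\theta\xi)=\sum a_i(\theta)c_i(\xi)$ gives
$$\sum_i|c_i(\xi)|^2=\int_{O(n)}|m(\theta\xi)|^2d\theta=\|m(|\xi|\,\cdot)\|_{L_2(\mathbb S)}^2.$$
Now use (13).

(c) We first prove an inequality for Bessel functions. For $l\in\mathbb Z$ and $L>0$,
$$I_l:=\int_0^LJ_l(u)^2u\,du\le\frac1{1+|l|}\int_0^Lu\,du.\tag{14}$$
Multiply the recurrences $J_{l-1}+J_{l+1}=2lJ_l/u$ and $J_{l-1}-J_{l+1}=2J_l'$, and integrate against $u\,du$. This gives $I_{l-1}-I_{l+1}=2lJ_l(L)^2\ge0$ for $l\ge1$. Since $I_{-l}=I_l$, we get $I_l\le I_{l'}$ for the $|l|+1$ integers $l'\in[-|l|,|l|]$ with the parity of $l$. Together with $\sum_{l'\in\mathbb Z}J_{l'}^2=1$, this proves (14).

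Every torus in $O(n)$ is conjugate into the standard torus $\mathbb T=SO(2)^\nu$, where $\nu=[n/2]$. The hypotheses on $m$ are invariant under composition with orthogonal maps. Taking the direct sum of factorizations on the $\iota$ components costs a factor $\iota^{1/2}$. So it suffices to treat $K=\mathbb T$.

For a character $\chi\in\mathbb Z^\nu$ of $\mathbb T$, let $u^\chi$ be the corresponding isotypic component of $u\in H^t$, and put $w(\chi)=\prod_i(1+|\chi_i|)$. Write $x_i,\xi_i\in\mathbb R^2$ for the components of $x,\xi$ in the rotation planes. Then
$$u^\chi(\xi)=\int(u^\chi)^\vee(x)\int_{\mathbb T}\overline{\chi(\theta)}e^{-i\langle x,\theta\xi\rangle}d\theta\,dx,$$
and the inner integral has modulus $\prod_i|J_{\chi_i}(|x_i||\xi_i|)|$. By Cauchy–Schwarz,
$$|u^\chi(\xi)|^2\lesssim\|u^\chi\|_{H^t}^2\int(1+|x|^2)^{-t}\prod_iJ_{\chi_i}(|x_i||\xi_i|)^2dx\lesssim w(\chi)^{-1}\|u^\chi\|_{H^t}^2 .$$
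For the last inequality, apply (14) and the layer-cake formula in each plane in turn. This is legitimate because the weight is radially decreasing in each $x_i$, and remains so after the other variables are integrated out.

The $u^\chi$ are orthogonal in $H^t$, and at most five $m_j$ contribute at each point. Hence $\sum_\chi w(\chi)|m^\chi(\xi)|^2\lesssim B_t(m)^2$. Finally,
$$m(\theta\xi)=\sum_{\max|\chi_i|\le N}\frac{\chi(\theta)}{w(\chi)^{1/2}}\cdot w(\chi)^{1/2}m^\chi(\xi),$$
and the sum of $w(\chi)^{-1}$ over this range is $\lesssim(\log(2+N))^\nu$. ∎

Let $P_0$ project, on every sphere centred at the origin, onto $\mathcal H_0$. For $k\ge1$, let $P_k$ project onto the degrees $2^{k-1}\le l<2^k$.

**Lemma 7.** *If $u$ is smooth and supported in $A$, and $0\le t\le s$, then*
$$\|P_ku\|_{H^t}\lesssim2^{-k(s-t)}\|u\|_{H^s}.$$

*Proof.* The operator $P_k$ is a sum of isotypic projections for the action of $O(n)$ on $L_2(\mathbb R^n)$. It therefore commutes with $\Delta$ and is contractive on every $H^s$. This settles bounded $k$, and hence the case $n=1$.

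The operator $\Omega=\sum_{i<j}(\xi_i\partial_j-\xi_j\partial_i)^2$ acts in degree $l$ as $-l(l+n-2)$. Let $\zeta\in C_c^\infty$ equal $1$ on $A$. For integers $r\ge0$,
$$\|P_k(\zeta v)\|_2\lesssim2^{-2kr}\|\Omega^r(\zeta v)\|_2\lesssim2^{-2kr}\|v\|_{H^{2r}}.$$
Interpolation gives the case $t=0$. The inequality $\|v\|_{H^t}\le\|v\|_2^{1-t/s}\|v\|_{H^s}^{t/s}$ gives the rest. ∎

## 5. Proofs of Theorems 1 and 2

The set $G_0=\{g:b(g)=0\}$ is a subgroup. The value $m(0)$ contributes a multiple of the conditional expectation onto $\mathcal LG_0$. We may therefore assume that $m(0)=0$ and $\|m\|_{X,\gamma}\le1$. With $m_j=\varphi\,m(2^j\cdot)$, we have $m=\sum m_j(2^{-j}\cdot)$ and
$$\|m_j\|_X\le(1+|j|)^{-\gamma}.\tag{15}$$
All estimates are tested on finite sums $f$, so they pass to pointwise limits of symbols. We may thus keep only finitely many $m_j$.

### Proof of Theorem 1

Mollifying each $m_j$ preserves (15). So it suffices to prove uniform bounds for all regular symbols satisfying (15).

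Put $m^{(k)}=\sum_j(P_km_j)(2^{-j}\cdot)$ and $N=2^k$. By Lemma 7, $m=\sum_km^{(k)}$ with uniform convergence. We shall find a compact group $K\supset\alpha(G)$ and numbers $t>n/2$ and $c>0$ such that
$$B_t(m^{(k)})+\|m^{(k)}\|_K\lesssim2^{-3ck}.\tag{16}$$

Assume this for the moment. Proposition 5(b), with $\varepsilon$ small, and (13) give $\|T_{m^{(k)}}\|_{\rm weak}\lesssim2^{-2ck}$. Apply (3) with the levels $\mu_k=(1-2^{-c})2^{-ck}\mu$. This gives $\|T_m\|_{\rm weak}\lesssim1$. Interpolation with $L_2$ and duality then give the stated $L_p$ bounds. It remains to prove (16).

*Case 3.* Take $K=\overline{\alpha(G)}$. If $\alpha(G)$ is virtually abelian, the identity component of $K$ is a torus. For $n/2<t<s$, Lemmas 6(c) and 7 bound the left side of (16) by a constant times $(1+k)^{n/4}N^{t-s}$, as required.

If $G$ has no nonabelian free subgroup, neither does $\alpha(G)$. The Tits alternative in characteristic zero [Tit72] then makes $\alpha(G)$ virtually solvable. The identity component of $K$ is compact, connected and solvable, hence a torus. So $\alpha(G)$ is virtually abelian, as the theorem asserts.

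*Cases 1 and 2 for $n\le2$.* The argument for case 3 applies with $K=O(n)$. In case 2, use that $\|u\|_{H^{s'}}\lesssim\|u\|_{C^s}$ for $s'<s$ and $u$ supported in $A$.

*Cases 1 and 2 for $n\ge3$.* Take $K=O(n)$. We may assume $\gamma\le1/2$. Put $\kappa=n-2$ in case 1 and $\kappa=n-3$ in case 2. The hypothesis is then $s>n/2+\kappa(1/2-\gamma)$.

In case 2, decrease $s$ slightly, keeping this inequality. Then both $\|m_j\|_{H^s}$ and $\sup_r\|m_j(r\,\cdot)\|_{H^s(\mathbb S)}$ are $\lesssim(1+|j|)^{-\gamma}$. In both cases we claim that
$$\|P_km_j\|_{H^t}\lesssim N^{t-s}(1+|j|)^{-\gamma}\qquad(0\le t\le s),\tag{17}$$
$$N^{n-3/2}\sup_r\|P_km_j(r\,\cdot)\|_{L_2(\mathbb S)}\lesssim N^{(n+\kappa)/2-s}(1+|j|)^{-\gamma}.\tag{18}$$
Estimate (17) is Lemma 7. In case 2, (18) follows from the $H^s(\mathbb S)$ bound. In case 1, it follows from (17) with $t=0,1$ and the inequality
$$\sup_r\|u(r\,\cdot)\|_{L_2(\mathbb S)}^2\lesssim\|u\|_2\|u\|_{H^1}\qquad(\operatorname{supp}u\subset A),$$
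which is obtained by differentiating in $r$.

Split $m^{(k)}$ into the scales $|j|\le J$ and $|j|>J$, where $J=N^\kappa$. Apply Lemma 6(a) and (17) to the first part, and Lemma 6(b) and (18) to the second. This gives
$$\|m^{(k)}\|_{O(n)}\lesssim N^{t-s}J^{1/2-\gamma}(1+\log J)^{1/2}+N^{(n+\kappa)/2-s}J^{-\gamma}\lesssim(1+k)^{1/2}N^{t+\kappa(1/2-\gamma)-s}.$$
The last exponent is negative when $t>n/2$ is close to $n/2$. Together with (17), this proves (16). ∎

**Remark.** A nonzero radial regular symbol has $R(m)=1$ and $\|m\|_K=\|m\|_\infty$. So Proposition 5 and radial mollification give weak type $(1,1)$ for radial $m$ with $\|m\|_{H^s,0}<\infty$, $s>n/2$, on every discrete group. For discrete groups, this removes amenability from the theorem of [CCP22].

### Proof of Theorem 2

The case $p=2$ is trivial. Put $\kappa=(n-3)_+$. We may assume $\gamma\le\delta$.

Choose $\psi\in C_c^\infty(B(0,1/8))$ with integral $1$ and vanishing moments of orders $1,\dots,[s]$, and put $\psi_k=2^{kn}\psi(2^k\cdot)$. Define
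$$m_{j,0}=m_j*\psi_0,\qquad m_{j,k}=m_j*(\psi_k-\psi_{k-1})\quad(k\ge1).$$
These functions are smooth and supported in $A$, and $m_j=\sum_km_{j,k}$. With $N=2^k$, Taylor's formula gives $\|\partial^\beta m_{j,k}\|_\infty\lesssim N^{|\beta|-s}(1+|j|)^{-\gamma}$ for every $\beta$. Consequently,
$$\|m_{j,k}\|_{C^t}+\|m_{j,k}\|_{H^t}\lesssim N^{t-s}(1+|j|)^{-\gamma}\qquad(t\ge0).$$

Let $I$ be a set of scales on which $(1+|j|)^{-\gamma}\le w$. Let $T_{I,k}$ be the multiplier with symbol $\sum_{j\in I}m_{j,k}(2^{-j}\cdot)$. Its norm on $L_2$ is $\lesssim wN^{-s}$. For $1<q<\infty$ and $\varepsilon>0$,
$$\|T_{I,k}\|_{q,\rm cb}\lesssim wN^{-s}N^{n/2+\varepsilon}\min(|I|,N^\kappa)^{1/2}.$$
The bound with $|I|$ follows from Proposition 5(a) and Lemma 6(a). The bound with $N^\kappa$ follows from case 2 of Theorem 1, as proved for regular symbols, with $\gamma=0$ and smoothness $(n+\kappa)/2+\varepsilon$.

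For $2\delta<\sigma<1$, choose $q\in(1,\infty)$ with $\frac1p-\frac12=\sigma(\frac1q-\frac12)$. Interpolation gives
$$\|T_{I,k}\|_{p,\rm cb}\lesssim wN^{-s+(n/2+\varepsilon)\sigma}\min(|I|,N^\kappa)^{\sigma/2}.$$
Apply this to the sets $\{2^i\le1+|j|<2^{i+1}\}$ for $0\le i<k\kappa$, and to $\{1+|j|\ge N^\kappa\}$. Since $\sigma/2>\gamma$, we obtain
$$\|T_m\|_{p,\rm cb}\lesssim\sum_{k\ge0}(1+k)\,2^{k[-s+(n/2+\varepsilon)\sigma+\kappa(\sigma/2-\gamma)]}.$$
As $\sigma\downarrow2\delta$ and $\varepsilon\downarrow0$, the bracket tends to $s(n,p,\gamma)-s<0$. So the series converges for suitable $\sigma$ and $\varepsilon$. ∎

## 6. Counterexamples

Let $\mathfrak S_\infty$ be the group of finitely supported permutations of $\mathbb N$. Put
$$G_n=\big(\mathbb Q^n\rtimes O_n(\mathbb Q)\big)\times\mathfrak S_\infty,\qquad b(x,\theta,\pi)=x,\qquad\alpha_{(x,\theta,\pi)}=\theta .$$
Write $\|T_m\|_p$ for the ordinary operator norm on $L_p(\mathcal LG_n)$. By duality we may assume $p\ge2$.

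The symbols with $\|m\|_{X,\gamma}<\infty$ form a Banach space on which point evaluations are continuous. By the uniform boundedness principle, either hypothesis of Theorem 3 implies
$$\|T_m\|_p\le C\|m\|_{X,\gamma}\tag{19}$$
for the corresponding space $X$. We test (19) on symbols $m\in C_c^\infty(\mathbb R^n\setminus\{0\})$.

**Lemma 8.** *For finite families $\theta_i\in O(n)$ and $x_i,y_j\in\mathbb R^n$, entrywise multiplication by the matrix $\big(m(x_i+\theta_iy_j)\big)_{i,j}$ has norm at most $\|T_m\|_p$ on the Schatten class $S_p$.*

*Proof.* Reflections along rational vectors generate a dense subgroup of $O(n)$. By continuity, we may therefore take all the data rational. By adding points, we may take the matrix square.

Put $g_i=(x_i,\theta_i)$ and $h_j=(y_j,1)$, so that $b(g_ih_j)=x_i+\theta_iy_j$. The algebra $\mathbb C[\mathfrak S_\infty]$ contains systems of matrix units $(e_{ij})$ of every size. For a scalar matrix $a$, let
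$$f_a=\sum_{i,j}a_{ij}\lambda_{g_ih_j}\otimes e_{ij}=\Big(\sum_i\lambda_{g_i}\otimes e_{ii}\Big)\Big(1\otimes\sum_{i,j}a_{ij}e_{ij}\Big)\Big(\sum_j\lambda_{h_j}\otimes e_{jj}\Big).$$
The outer factors are unitaries in the corner cut out by $1\otimes\sum e_{ii}$. Hence $\|f_a\|_p=\tau(e_{11})^{1/p}\|a\|_{S_p}$. Finally, $T_mf_a=f_{a'}$ with $a'_{ij}=m(x_i+\theta_iy_j)a_{ij}$. ∎

### The classical obstruction

Let $\zeta\in C_c^\infty(B(e_1,1/2))$ equal $1$ on $B(e_1,1/4)$. Put $c=1/(8\sqrt n)$ and
$$m(\xi)=\zeta(\xi)\exp\big(i\pi Nc^{-2}|\xi-e_1|^2\big).$$
Then $\|m\|_{C^s,\gamma}\lesssim N^s$. For $x,y\in\{0,\dots,N-1\}^n$ we have $m(e_1+c(x+y)/N)=e^{i\pi|x+y|^2/N}$.

This matrix is $N^{n/2}$ times a unitary, so its $S_p$ norm is $N^{n/2+n/p}$. Its entrywise product with its conjugate is the all-ones matrix, whose norm is $N^n$. Lemma 8 gives $\|T_m\|_p\ge N^{n\delta}$. Hence (19) with $X=C^s$ forces
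$$s\ge n\delta.\tag{20}$$

### The rotational obstruction

Assume $n\ge3$, fix an integer $N\ge2$, and put $D=d_N\asymp N^{n-2}$. For $N\le l<2N$, choose a real orthonormal basis $(Y_{l,a})_a$ of $\mathcal H_l$. Define
$$F_a=N^{-1/2}\sum_{l=N}^{2N-1}Y_{l,a}\qquad(1\le a\le D).$$
Then $\|F_a\|_{L_2(\mathbb S)}=1$.

**Lemma 9.** *Suppose that there are radii $r_1,\dots,r_D$ with $m(r_a\omega)=F_a(\omega)$ for all $\omega\in\mathbb S$. Then*
$$\|T_m\|_p\gtrsim N^{(2n-3)\delta}.$$

*Proof.* Give $\{1,\dots,D\}$ counting measure. Consider the integral operators
$$V,W:L_2(\{1,\dots,D\}\times\mathbb S)\to L_2(O(n))$$
with kernels $F_a(\theta\omega)$ and $F_a(\theta\omega)^2$, respectively. The kernel of $W$ is that of $V$ multiplied by $m(\theta\,r_a\omega)$.

We have $\langle W1,1\rangle=D$, and the constant function $1$ in the domain has norm $\sqrt D$. Hence
$$\|W\|_{S_p}\ge\sqrt D.$$

For $u=(u_a)$, let $u_{l,a}$ be the component of $u_a$ in $\mathcal H_l$. Then
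$$Vu(\theta)=N^{-1/2}\sum_{l=N}^{2N-1}\sum_{a=1}^D\big\langle u_{l,a}\circ\theta^{-1},Y_{l,a}\big\rangle .$$
Schur orthogonality gives
$$\|Vu\|_2^2=\sum_{l=N}^{2N-1}\frac1{Nd_l}\sum_{a=1}^D\|u_{l,a}\|_2^2 .$$
Thus the nonzero singular values of $V$ are $(Nd_l)^{-1/2}$, with multiplicity $Dd_l$, for $N\le l<2N$. Therefore
$$\|V\|_{S_p}\asymp N^{-(n-1)/2}(DN^{n-1})^{1/p},$$
and
$$\frac{\|W\|_{S_p}}{\|V\|_{S_p}}\gtrsim(DN^{n-1})^{1/2-1/p}\asymp N^{(2n-3)\delta}.$$

To apply Lemma 8, approximate the measures on $O(n)$ and $\mathbb S$ weakly by finitely supported probability measures. The kernel of $V$ is a finite sum of products of continuous functions. Its singular values depend continuously on the two resulting finite Gram matrices, so they converge. The quantity $\langle W1,1\rangle$ also converges. In the normalized point-mass bases, the matrix of $W$ is the entrywise product of the matrix of $V$ with $\big(m(\theta\,r_a\omega)\big)$. Lemma 8 now gives the result. ∎

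We next choose the bases so that the $F_a$ are almost bounded. Random bases are a familiar device for this purpose [Va97].

**Lemma 10.** *For every $\varepsilon>0$, the bases can be chosen so that, on $A$ and for all $a$ and $\beta$,*
$$\big|\partial^\beta[F_a(\xi/|\xi|)]\big|\le C_{n,\varepsilon,\beta}\,N^{|\beta|+\varepsilon}.$$

*Proof.* Choose the bases independently, according to Haar measure. For fixed $\omega$, the vector $(Y_{l,a}(\omega))_a$ is uniformly distributed on the sphere of radius $\sqrt{d_l}$ in $\mathbb R^{d_l}$. Its coordinates are symmetric, and their even moments are at most those of a standard Gaussian. By independence in $l$,
$$\mathbb E\,F_a(\omega)^{2k}\le(2k-1)!!.$$
So, for fixed $k$, some choice of bases satisfies $\sum_a\|F_a\|_{2k}^{2k}\le(2k-1)!!\,D$.

The function $F_a^k$ is a spherical polynomial of degree at most $2kN$. The space of such polynomials is rotation invariant and has dimension $\lesssim_kN^{n-1}$. Hence
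$$\|F_a\|_\infty^{2k}\lesssim_kN^{n-1}\|F_a^k\|_2^2\lesssim_kN^{2n-3}.$$
Taking $k$ large gives $\|F_a\|_\infty\lesssim N^\varepsilon$. Bernstein's inequality for spherical polynomials gives the derivative bounds. ∎

### Proof of Theorem 3

Fix $\chi\in C_c^\infty(-1/2,1/2)$ with $\chi(0)=1$. For $0\le i<N$ put
$$v_{i,a}(\xi)=\chi\big(4N(|\xi|-1)-i\big)\,F_a(\xi/|\xi|).$$
This function equals $F_a$ on the sphere of radius $1+i/(4N)$. It is supported in a shell of width $1/(4N)$ inside $\{7/8<|\xi|<5/4\}$. The shells for different $i$ are disjoint, and so are all their dyadic dilates. By Lemma 10,
$$\|\partial^\beta v_{i,a}\|_\infty\lesssim N^{|\beta|+\varepsilon},\qquad\|\partial^\beta v_{i,a}\|_2\lesssim N^{|\beta|-1/2+\varepsilon}.$$
Interpolation gives the corresponding bounds of fractional order.

*Sobolev case.* Use one shell at each of $D$ scales:
$$m(\xi)=\sum_{a=1}^Dv_{0,a}(2^{-a}\xi).$$
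Then $\|m\|_{H^s,\gamma}\lesssim D^\gamma N^{s-1/2+\varepsilon}$. Lemma 9 and (19) give
$$N^{(2n-3)\delta}\lesssim N^{(n-2)\gamma+s-1/2+\varepsilon}.$$
Let $N\to\infty$ and then $\varepsilon\to0$. This proves part 2.

*Hölder case.* Use $N$ shells at each scale. Write $a-1=j(a)N+i(a)$ with $0\le i(a)<N$, and put
$$m(\xi)=\sum_{a=1}^Dv_{i(a),a}(2^{-j(a)}\xi).$$
Here $1+j(a)\lesssim N^{n-3}$, so $\|m\|_{C^s,\gamma}\lesssim N^{(n-3)\gamma+s+\varepsilon}$. Lemma 9 and (19) now give
$$s\ge(2n-3)\delta-(n-3)\gamma=n\delta+(n-3)(\delta-\gamma).$$
Together with (20), which holds for all $n\ge1$, this proves part 1. ∎

### Proof of Corollary 4

Put $k=[n/2]+1$. Condition (2) is equivalent to $\|m\|_{C^k,\gamma}<\infty$. The index $s(n,p,\gamma)$ increases strictly with $\delta$, and as $\delta\uparrow1/2$ it tends to
$$s_*=\tfrac n2+(n-3)_+\big(\tfrac12-\gamma\big)_+ .$$
By Theorems 2 and 3, boundedness for all groups and all $1<p<\infty$ holds exactly when $k\ge s_*$. This inequality is equivalent to $\gamma\ge\gamma_n$. If $\gamma>\gamma_n$ or $n\le4$, then $k>s_*$, and Theorem 1 gives weak type $(1,1)$. ∎
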